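\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Risk}{\mathrm{Risk}}
\newcommand{\Thr}{\mathrm{Thr}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{Majority Is Asymptotically Optimal for Coin Flipping\\ under Adaptive Corruptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the limiting resilience of full-information coin flipping against an adaptive adversary. In every $n$-party protocol, with any number of turns and messages of any length, $t$ corruptions force one of the two outcomes except with probability $\Phi(-t/\sqrt n)+\tilde O(n^{-1/4})$, where $\Phi$ is the normal distribution function. Majority attains this value. We also obtain the limiting trade-off between the two outcomes and the exact error exponent for $\sqrt n\ll t\ll n$. The optimality of majority is specific to this model: if the adversary sees a message before corrupting its sender, an interactive protocol does strictly better.

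Our attacks realize couplings that are short in the Hamming distance over parties. A fixed-point argument selects two attacks for which the output of the protocol is a likelihood-ratio test. We then compare this testing problem with a Gaussian shift.
\end{abstract}

\section{Introduction}

In collective coin flipping, $n$ parties use a broadcast channel to produce a common random bit. An unbounded adversary watches the channel and corrupts up to $t$ parties as the execution unfolds. The simplest protocol has every party announce a fair bit and takes the majority. A designer who wants to do better has two resources:
\begin{enumerate}[(i),noitemsep]
\item \textit{richer messages}, which may be long, biased and dependent on the past, and
\item \textit{interaction}, which lets a party speak many times and lets the protocol discount parties that look suspicious.
\end{enumerate}

Ben-Or and Linial~\cite{BL85} showed that majority withstands about $\sqrt n$ adaptive corruptions and conjectured that no protocol withstands more. When neither resource is used, threshold functions are exactly optimal~\cite{LLS89}. For general protocols, Haitner and Karidi-Heller~\cite{HK20} confirmed the conjecture up to polylogarithmic factors. This leaves open what the optimal resilience is, and whether majority achieves it. We show that asymptotically the two resources gain nothing, not even a constant factor.

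\head{Problem setup.} A protocol $\Pi$ is a finite rooted tree whose nodes are the partial transcripts. Each internal node $h$ has a speaker $i(h)\in[n]$ and a distribution $P_h$ of full support on its children. Each leaf $x\in\cL$ has an output $f(x)\in\{+1,-1\}$. An honest execution walks down from the root according to the $P_h$, and $P(h)$ denotes the probability that it visits $h$. None of our bounds depends on the depth or the degrees of the tree.

\head{Adaptive adversary.} At node $h$ the adversary may corrupt the speaker, \emph{before} the next message is drawn. Corruption is permanent. If the speaker is corrupted, the adversary picks the child. Otherwise the child is drawn from $P_h$. A \emph{$t$-adversary} corrupts at most $t$ parties in every execution.

\begin{remark}
Parties with independent private coins are covered. Take $P_h$ to be the conditional law of the next message given the transcript $h$. Our attacks read only the transcript and send only messages in the support of $P_h$, so an uncorrupted speaker still follows $P_h$. As in~\cite{HK20}, parties speak one at a time and corruptions may occur between any two messages.
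\end{remark}

\head{Resilience.} For $b\in\{+,-\}$, let $\eps_b(\Pi,t)$ be the least probability of $f\neq b$ that a $t$-adversary can achieve. We study
\[
\eps(n,t):=\sup_{\Pi}\ \min\{\eps_+(\Pi,t),\ \eps_-(\Pi,t)\},
\]
where the supremum is over $n$-party protocols. Thus in every protocol some outcome can be forced except with probability $\eps(n,t)$. The direction cannot be prescribed. If the output is the AND of $n$ bits that are each $0$ with probability $1/n$, then $o(n)$ corruptions barely help to make it $1$~\cite{HK20}.

The \emph{threshold protocol} $\Thr_z$ has each party announce one fair sign, and outputs $+1$ if and only if the sum exceeds $z\sqrt n$. Majority is $\Thr_0$. Logarithms are natural, and constants in $O(\cdot)$ are absolute.

\head{Organization.} Sections~\ref{sec:contrib} and~\ref{sec:related} describe the results and earlier work. Section~\ref{sec:coupling} reduces the design of an attack to a testing problem. Section~\ref{sec:exponent} derives the error exponent and Section~\ref{sec:gauss} the Gaussian limit. Section~\ref{sec:strong} treats strongly adaptive adversaries.

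\section{Our contributions}\label{sec:contrib}

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|c|}
\hline
Adversary & Corruptions & Majority & Best protocol\\ \hline
Adaptive & $\log n\ll t\ll\sqrt n$ & $\frac12-(1+o(1))\frac{t}{\sqrt{2\pi n}}$ & same (Corollary~\ref{cor:regimes})\\ \hline
Adaptive & $t\sim\kappa\sqrt n$ & $\Phi(-\kappa)+o(1)$ & same (Corollary~\ref{cor:regimes})\\ \hline
Adaptive & $\sqrt n\ll t\ll n$ & $\exp\big(-(1+o(1))\frac{t^2}{2n}\big)$ & same (Theorem~\ref{thm:exponent})\\ \hline
Strongly adaptive & $t\sim\kappa\sqrt n$ & $\Phi(-2\kappa)+o(1)$ & $\ge\Phi(-\sqrt2\,\kappa)-o(1)$ (Theorem~\ref{thm:strong})\\ \hline
\end{tabular}
\caption{Probability that the best attack fails to force its outcome. For general protocols, the attack of~\cite{HK20} fails with probability $O(1/\log\log n)$ using $\sqrt n\,\mathrm{polylog}(n)$ corruptions.}
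\label{tab:results}
\end{table}

\noindent\textbf{The optimal resilience.} Our main result, Theorem~\ref{thm:main}, is that
\[
\eps(n,t)=\Phi(-t/\sqrt n)+O\big(n^{-1/4}\log^{3/4}n\big)
\]
uniformly in $t$, and that majority attains this value. Theorem~\ref{thm:tradeoff} shows more: up to a vanishing error, the threshold protocols realize the entire optimal trade-off between $\eps_+$ and $\eps_-$.

\head{The optimal exponent.} Theorem~\ref{thm:exponent} gives a non-asymptotic bound whose exponent agrees with that of majority, including the constant, for $\sqrt n\ll t\ll n$. In particular it answers the question in~\cite{HK20} of whether the failure probability can be lowered to $2^{-\mathrm{polylog}(n)}$.

\head{Attacks from couplings.} Acharya, Sun and Zhang~\cite{ASZ21} measure the power of a manipulation attack by the earth-mover distance under the Hamming metric on users. A coupling that changes few users is an attack. They bound its length user by user in terms of the information that each message carries, and conclude with Le Cam's two-point method.

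We follow this plan with two changes. First, a coordinate is now everything that one party says, and the coupling must commit to changing a party before hearing it (Lemma~\ref{lem:attack}). Second, we use the two-point method in reverse. We are given a test, namely the output $f$, and we construct two hypotheses for which it is optimal (Lemma~\ref{lem:fixed}). The relation between cost and information then shows that these hypotheses are at least as easy to distinguish as two unit Gaussians at distance about $2t/\sqrt n$.

\head{Where majority is not optimal.} A strongly adaptive adversary sees each message before deciding whether to corrupt its sender. Theorem~\ref{thm:strong} gives an interactive protocol that tolerates a factor $\sqrt2-o(1)$ more such corruptions than majority, at the same failure probability.

\medskip
Table~\ref{tab:results} collects these results. We do not determine the leading constant of the bias for $t=O(\log n)$, the constant in the exponent for $t=\Theta(n)$, or the optimal constant against strongly adaptive adversaries. Our attacks are not computationally efficient.

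\section{Related work}\label{sec:related}

Lichtenstein, Linial and Saks~\cite{LLS89} proved that threshold functions are optimal when each party sends one uniform bit. For one message of arbitrary length per party, attacks with $\tilde O(\sqrt n)$ corruptions were given by Goldwasser, Kalai and Park~\cite{GKP15} for symmetric protocols and by Kalai, Komargodski and Raz~\cite{KKR18} in general. In that setting, and for a single corruption, Khorasgani, Maji and Wang~\cite{KMW21} showed that threshold protocols are within a factor of two of the optimum.

The closest work is~\cite{HK20}, which first handled many turns. From it we take the idea of corrupting parties at random and tilting their messages gently, so that the transcript says little about who is corrupted. Their tilt follows the honest expected outcome, and large jumps of that martingale are removed in a separate stage. We choose the tilts of two opposing adversaries jointly, and treat jumps of all sizes together.

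The coupling view of concentration is due to Marton~\cite{Mar86}. Etesami, Mahloujifar and Mahmoody~\cite{EMM20} gave efficient online attacks of this kind for single-turn protocols. Efron~\cite{Efr26} recently showed that in a multi-round protocol any event of probability $p$ can be forced with $O(\sqrt{n\log(1/p)})$ expected corruptions, and applied this to Byzantine agreement. Both results need a strongly adaptive adversary, and the AND example shows that they fail without one. Khorasgani, Maji and Mukherjee~\cite{KMM19} improved on majority against a different adversary, which may restart one party.

Static adversaries are much weaker. One-round protocols tolerate $\Omega(n/\log^2n)$ static corruptions~\cite{AL93}, and interactive ones tolerate a constant fraction~\cite{AN93}. See~\cite{CG26} for a recent attack on one-round protocols with long messages.

Two tools in Section~\ref{sec:gauss} have classical models. Lemma~\ref{lem:tanaka} is a discrete form of the It\^o--Tanaka formula~\cite{RY99}. Comparing a martingale problem with its Gaussian limit through a value function goes back at least to Mertens and Zamir~\cite{MZ77}.

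\section{Paying by the party: from couplings to attacks}\label{sec:coupling}

Fix a protocol. We build two attacks at once, one for each outcome, from a real labeling $\ell$ of the nodes. Write $\ell_0$ for the label of the root. Let $Y_i(h)$ be the sum of the increments of $\ell$ along the edges from the root to $h$ on which party $i$ speaks. Then $\sum_iY_i(h)=\ell(h)-\ell_0$. For real $u$, put $[u]_+=\max\{u,0\}$ and $[u]_-=\max\{-u,0\}$. Throughout, $\sum_x$ at an internal node $h$ runs over the children of $h$, and $i=i(h)$.

\begin{definition}
For an internal node $h$ and $b\in\{+,-\}$, let
\[
Z^b(h)=\sum_xP_h(x)\,e^{[Y_i(x)]_b-[Y_i(h)]_b},\qquad Z(h)=\max\{Z^+(h),Z^-(h)\}.
\]
One of $[Y_i(h)]_+$ and $[Y_i(h)]_-$ is zero, so $Z(h)\ge1$. The \emph{cost} of $h$ is $c(h)=1-1/Z(h)$. For any node $h$, let $\Lambda(h)$ be the sum of $c$, and $\zeta(h)$ the product of $Z$, over the strict ancestors of $h$. The labeling is \emph{balanced} if $Z^+=Z^-$ at every internal node.
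\end{definition}

A balanced labeling defines two laws on transcripts, with transition probabilities and node probabilities
\begin{equation}\label{eq:Q}
Q^b_h(x)=\frac{P_h(x)\,e^{[Y_i(x)]_b-[Y_i(h)]_b}}{Z(h)},
\qquad
Q^b(h)=\frac{P(h)}{\zeta(h)}\prod_{j=1}^ne^{[Y_j(h)]_b}.
\end{equation}
Since $[u]_+-[u]_-=u$, we have $Q^+(h)/Q^-(h)=e^{\ell(h)-\ell_0}$. So $\ell-\ell_0$ is the log-likelihood ratio, and $Y_j$ is party $j$'s share of it. Put $H(h)=\sqrt{Q^+(h)Q^-(h)}$ and $H_h(x)=\sqrt{Q_h^+(x)Q_h^-(x)}$.

\begin{theorem}\label{thm:reduction}
For all $s,M>0$ there is a balanced labeling such that, at every leaf $x$,
\begin{equation}\label{eq:terminal}
\Lambda(x)<s\qquad\text{and}\qquad \ell(x)=Mf(x)\,(s-\Lambda(x)).
\end{equation}
For this labeling, let $\alpha_b=Q^b(f\ne b)$. Then for every integer $t\ge s$,
\begin{equation}\label{eq:round}
\eps_b(\Pi,t)\le\alpha_b+\exp\Big(-\frac{(t-s)^2}{2t}\Big),
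\end{equation}
and
\begin{equation}\label{eq:risk}
e^{\ell_0/2}\alpha_++e^{-\ell_0/2}\alpha_-=\Risk:=\sum_{x\in\cL}H(x)\,e^{-|\ell(x)|/2}.
\end{equation}
\end{theorem}

The proof has two parts. The first moves $P$ to $Q^b$ while touching at most $s$ parties on average.

\begin{lemma}\label{lem:attack}
Let $\ell$ be balanced, with $\Lambda\le s$ at every leaf. For each $b$ there is an adaptive adversary under which the transcript has law $Q^b$. The number $K$ of parties it corrupts satisfies $\Pr(K\ge t)\le\exp(-(t-s)^2/(2t))$ for all $t\ge s$.
\end{lemma}

\begin{proof}
Let $\rho_j(h)=e^{[Y_j(h)]_b}-1\ge0$. At node $h$, if the speaker $i$ is uncorrupted, the adversary corrupts it with probability $c(h)$. If $i$ is now corrupted, the adversary picks a child $x$ with probability proportional to $P_h(x)\rho_i(x)$. We claim that for every node $h$ and every $C\subseteq[n]$,
\begin{equation}\label{eq:joint}
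\Pr(\text{$h$ is reached with corrupted set $C$})=\frac{P(h)}{\zeta(h)}\prod_{j\in C}\rho_j(h).
\end{equation}
This holds at the root, where every $\rho_j$ is zero. Suppose it holds at $h$. Fix $C\not\ni i$ and let $p$ be the right side of~\eqref{eq:joint}. After the corruption decision, the set $C$ has probability $p/Z(h)$, and $C\cup\{i\}$ has probability
\[
p\,\big(\rho_i(h)+c(h)\big)=p\Big(e^{[Y_i(h)]_b}-\frac1{Z(h)}\Big)=\frac{p}{Z(h)}\sum_xP_h(x)\rho_i(x).
\]
In particular, the adversary's rule is well defined whenever it is used. The child $x$ is therefore reached with set $C$ with probability $pP_h(x)/Z(h)$, and with set $C\cup\{i\}$ with probability $pP_h(x)\rho_i(x)/Z(h)$. The other $\rho_j$ do not change, so~\eqref{eq:joint} holds at $x$. Summing~\eqref{eq:joint} over $C$ gives~\eqref{eq:Q}.

Given the past, a new corruption occurs at $h$ with probability at most $c(h)$. For $a\ge1$ we have $1+(a-1)c\le e^{(a-1)c}$. Hence $a^{K}e^{-(a-1)\Lambda}$ is a supermartingale along the execution, where $K$ counts the corruptions so far. This gives $\EE a^K\le e^{(a-1)s}$. Take $a=t/s$ and apply Markov's inequality, using $t\log(t/s)-(t-s)\ge(t-s)^2/(2t)$.
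\end{proof}

The second part aligns the likelihood ratio with the output.

\begin{lemma}\label{lem:fixed}
For all $s,M>0$, some balanced labeling satisfies~\eqref{eq:terminal}.
\end{lemma}

\begin{proof}
Consider all labelings with values in $[-Ms,Ms]$. Map such a labeling $\ell$ to the labeling $\tilde\ell$ given by
\[
\tilde\ell(x)=Mf(x)\,[s-\Lambda(x)]_+\quad(x\in\cL),\qquad
\tilde\ell(h)=\log\frac{\sum_xp_x\,e^{\ell(x)}}{\sum_xp_x}\quad(h\notin\cL),
\]
where $p_x=P_h(x)e^{[Y_i(x)]_-}$, and $Y$ and $\Lambda$ are computed from $\ell$. This map is continuous and sends the cube to itself. By Brouwer's theorem it has a fixed point $\ell$. At every internal node,
\[
Z^+(h)=e^{-[Y_i(h)]_-}\sum_xp_x\,e^{\ell(x)-\ell(h)}=e^{-[Y_i(h)]_-}\sum_xp_x=Z^-(h),
\]
so $\ell$ is balanced.

Suppose that $\Lambda\ge s$ at some leaf. Then some node $h$ has $\Lambda(h)<s\le\Lambda(h)+c(h)$. Every leaf below $h$ has $\Lambda\ge s$, and so has label zero. By the fixed-point equation at internal nodes, $\ell$ vanishes on the whole subtree of $h$, including $h$ itself. Then $Z(h)=1$ and $c(h)=0$, a contradiction.
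\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Take the labeling of Lemma~\ref{lem:fixed}. Run the adversary of Lemma~\ref{lem:attack}, and give up if it asks for a $(t+1)$st corruption. This proves~\eqref{eq:round}. By~\eqref{eq:terminal}, $f$ is the sign of $\ell$ at every leaf. Also $e^{\ell_0/2}Q^+=He^{\ell/2}$ and $e^{-\ell_0/2}Q^-=He^{-\ell/2}$. Summing the first identity over the leaves with $\ell<0$ and the second over those with $\ell>0$ gives~\eqref{eq:risk}.
\end{proof}

It remains to bound $\Risk$. Condition~\eqref{eq:terminal} says that along each path, either the budget $s$ is nearly spent or the likelihood ratio is already decisive. The next two sections show that spending the budget makes $Q^+$ and $Q^-$ easy to tell apart.

\section{The error exponent}\label{sec:exponent}

\begin{theorem}\label{thm:exponent}
For all $1\le t\le n$,
\[
\eps(n,t)\le2\exp\Big(-\frac{t^2}{2(\sqrt n+3\sqrt t)^2}\Big).
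\]
If $t/\sqrt n\to\infty$ and $t/n\to0$, then $\eps(n,t)=\exp(-(1+o(1))\,t^2/(2n))$, and majority attains this exponent.
\end{theorem}

\subsection{Upper bound}

We compare $H$ with a mixture in which each party independently takes one of the two sides.

\begin{lemma}\label{lem:hellinger}
For every balanced labeling and every $0<\lambda<1/2$,
\[
\sum_{x\in\cL}H(x)\,e^{\lambda\Lambda(x)}\le\exp\Big(\frac{n\lambda^2}{2(1-2\lambda)}\Big).
\]
\end{lemma}

\begin{proof}
Give each party $j$ an independent uniform sign $\sigma_j$, and let it use the transitions $Q_h^{\sigma_j}$ whenever it speaks. By~\eqref{eq:Q}, the law $\bar Q$ of the resulting transcript and the weight $H$ are
\[
\bar Q=\frac P\zeta\prod_je^{|Y_j|/2}\cosh(Y_j/2),\qquad H=\frac P\zeta\prod_je^{|Y_j|/2}.
\]
Since $\log Z\ge1-1/Z$, we have $e^\Lambda\le\zeta$. Therefore
\[
He^{\lambda\Lambda}\le H\zeta^\lambda=P^\lambda\bar Q^{1-\lambda}\prod_j\frac{e^{\lambda|Y_j|/2}}{\cosh(Y_j/2)^{1-\lambda}}.
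\]
Put $\beta=\lambda/(1-\lambda)<1$. The logarithm of each factor in the product is at most
\[
\sup_{u\ge0}\,(\beta u-\log\cosh u)=\int_0^\beta\operatorname{artanh}(v)\,dv\le\frac{\beta^2}{2(1-\beta^2)}=\frac{\lambda^2}{2(1-2\lambda)}.
\]
Finally, $\sum_{\cL}P^\lambda\bar Q^{1-\lambda}\le1$ by H\"older's inequality.
\end{proof}

Apply Theorem~\ref{thm:reduction} with $M=1$, and let $\lambda=s/(n+2s)$. At every leaf, $|\ell|/2\ge\lambda(s-\Lambda)$. By~\eqref{eq:risk} and Lemma~\ref{lem:hellinger},
\[
2\min\{\alpha_+,\alpha_-\}\le\Risk\le\exp\Big(-\lambda s+\frac{n\lambda^2}{2(1-2\lambda)}\Big)=\exp\Big(-\frac{s^2}{2(n+2s)}\Big).
\]
Let $N=n+2t$ and choose $s=t\sqrt N/(\sqrt N+\sqrt t)$. Then
\[
\frac{s^2}{2(n+2s)}\ge\frac{s^2}{2N}=\frac{(t-s)^2}{2t}=\frac{t^2}{2(\sqrt N+\sqrt t)^2}.
\]
Since $\sqrt N+\sqrt t\le\sqrt n+3\sqrt t$, the upper bound in Theorem~\ref{thm:exponent} follows from~\eqref{eq:round}.

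\subsection{Lower bound}

Let $S_m$ be a sum of $m$ independent fair signs. The following computation is standard.

\begin{lemma}\label{lem:threshold}
For $t\le n$,
\[
\eps_+(\Thr_z,t)=\Pr(S_{n-t}+t\le z\sqrt n),\qquad \eps_-(\Thr_z,t)=\Pr(S_{n-t}-t>z\sqrt n).
\]
\end{lemma}

\begin{proof}
Let the uncorrupted speakers read their signs, in order, from one sequence of independent fair signs. If $k\le t$ signs are chosen by the adversary, the total is at most $S_{n-k}+k\le S_{n-t}+t$. Corrupting the first $t$ parties attains this bound. The other direction is symmetric.
\end{proof}

Hence $\eps(n,t)\ge\Pr(S_{n-t}>t)$. For $\sqrt n\ll t\ll n$, Stirling's formula shows that this is $\exp(-(1+o(1))t^2/(2n))$. This completes the proof of Theorem~\ref{thm:exponent}.

\section{The Gaussian limit}\label{sec:gauss}

We state the results first. Sections~\ref{sec:step}--\ref{sec:compare} develop the estimates, and Section~\ref{sec:finish} combines them.

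\begin{theorem}\label{thm:tradeoff}
There is an absolute constant $C$ with the following property. Let $n\ge2$, $1\le t\le\sqrt{n\log n}$ and $z\in\RR$, and put $\xi=C\sqrt{t\log n/n}$. Every $n$-party protocol $\Pi$ satisfies
\[
\eps_+(\Pi,t)\le\Phi\Big(z-\frac t{\sqrt n}\Big)+\xi
\qquad\text{or}\qquad
\eps_-(\Pi,t)\le\Phi\Big(-z-\frac t{\sqrt n}\Big)+\xi.
\]
For $\Thr_z$, the values $\eps_+$ and $\eps_-$ are within $\xi$ of $\Phi(z-t/\sqrt n)$ and $\Phi(-z-t/\sqrt n)$, respectively.
\end{theorem}

\begin{theorem}\label{thm:main}
For $n\ge2$ and $1\le t\le n$,
\[
\eps(n,t)=\Phi\Big(-\frac t{\sqrt n}\Big)+O\Bigg(\sqrt{\frac{\min\{t,\sqrt{n\log n}\}\,\log n}{n}}\Bigg).
\]
The same estimate holds for $\min_b\eps_b(\Thr_0,t)$.
\end{theorem}

The error term is $o(1)$ for all $t$, and it is $o(t/\sqrt n)$ once $t\gg\log n$. This gives the first two rows of Table~\ref{tab:results}.

\begin{corollary}\label{cor:regimes}
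If $t/\sqrt n\to\kappa$, then $\eps(n,t)\to\Phi(-\kappa)$. If $t/\log n\to\infty$ and $t/\sqrt n\to0$, then $\frac12-\eps(n,t)=(1+o(1))\,t/\sqrt{2\pi n}$.
\end{corollary}

\begin{remark}
Majority need not be exactly optimal for finite $n$. Let $n=4$ and $t=1$. Party 1 announces a fair sign, each other party repeats it with probability $2/3$, and the output is the majority of the last three signs. An adversary that corrupts party 1 fails with probability at least $7/27$. One that does not fails with probability at least $\frac12(\frac19+\frac49)=\frac5{18}$. Both exceed $1/4$, which is the best value for a threshold of three or four fair signs.
\end{remark}

\subsection{A one-step identity}\label{sec:step}

Fix a balanced labeling and an internal node $h$. For a child $x$, let $\Delta_x=\ell(x)-\ell(h)$. Define
\[
D_h(u)=\sum_x\big[Q_h^+(x)e^{-u/2}-Q_h^-(x)e^{u/2}\big]_b,
\]
with $b=+$ for $u\ge0$ and $b=-$ for $u<0$. Both formulas give the total variation distance at $u=0$. Thus $D_h$ is continuous, nonnegative and compactly supported.

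\begin{lemma}\label{lem:tanaka}
\begin{enumerate}[(a)]
\item Let $g$ be continuous and piecewise $C^2$, and let $g''$ include a point mass for each jump of $g'$. Then
\[
\sum_xH_h(x)\,g(\Delta_x)-g(0)=\int\big(g''(u)-\tfrac14g(u)\big)D_h(u)\,du.
\]
\item On each half-line, $e^{|u|/2}D_h(u)$ is at most $1$ and is nonincreasing in $|u|$. Hence the same is true of $D_h$.
\item If $y=Y_i(h)$ is the current share of the speaker, then $e^{|y|/2}D_h(-y)=c(h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $g\in C^2$, variation of constants gives
\[
g(\Delta)=g(0)\cosh\frac\Delta2+2g'(0)\sinh\frac\Delta2+\int_0^\Delta2\sinh\Big(\frac{\Delta-u}2\Big)\big(g''(u)-\tfrac14g(u)\big)\,du.
\]
Put $\Delta=\Delta_x$, multiply by $H_h(x)$ and sum over $x$. Since $H_h(x)e^{\pm\Delta_x/2}=Q_h^\pm(x)$, the first two terms contribute $g(0)$ and $0$. Moreover,
\[
2H_h(x)\sinh\Big(\frac{\Delta_x-u}2\Big)=Q_h^+(x)e^{-u/2}-Q_h^-(x)e^{u/2},
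\]
which has the sign of $\Delta_x-u$. This proves the identity for $g\in C^2$. The general case follows by mollifying $g$, because $D_h$ is continuous with compact support.

(b) The function equals $\sum_x[Q_h^+(x)-e^{u}Q_h^-(x)]_+$ for $u\ge0$, and $\sum_x[Q_h^-(x)-e^{-u}Q_h^+(x)]_+$ for $u\le0$.

(c) By symmetry assume $y\ge0$. By~\eqref{eq:Q},
\[
Q_h^-(x)=\frac{P_h(x)e^{[Y_i(x)]_-}}{Z(h)},\qquad e^yQ_h^+(x)=\frac{P_h(x)e^{[Y_i(x)]_+}}{Z(h)}.
\]
The smaller of the two is $P_h(x)/Z(h)$. Hence $\sum_x[Q_h^-(x)-e^yQ_h^+(x)]_+=1-1/Z(h)$.
\end{proof}

For the rest of the section, given $s>0$, put
\[
r=\frac{2s}n,\qquad\theta=\frac{2s}{\sqrt n}=r\sqrt n,\qquad w(h)=2\int_{-4r}^{4r}D_h(u)\,du.
\]
Let $W(h)$ be the sum of $w$ over the strict ancestors of $h$. When all the $\Delta_x$ are small, $w(h)$ is essentially their variance, so $W$ measures the information accumulated along a path. As a guide, suppose that each party speaks once and moves $\ell$ by $\pm r$. Then $\Lambda\approx s$ and $W\approx\theta^2$ at the leaves. We show that no protocol can spend $s$ while revealing much less.

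\subsection{Cost forces information}

\begin{lemma}\label{lem:clock}
Let $\omega>0$ and $\gamma=4\omega re^{-2r}/(1+\omega r^2)$. For every balanced labeling,
\[
\sum_{x\in\cL}H(x)\,e^{\gamma\Lambda(x)-\omega W(x)}\le e^{\omega\theta^2}.
\]
\end{lemma}

\begin{proof}
Give each party the potential $\psi(y)=1+\omega[r-|y|]_+^2$. Then $\psi''$ equals $2\omega$ on $(-r,r)$ and zero outside, plus a point mass $-4\omega r$ at zero. Fix an internal node $h$, drop it from the notation, and let $y=Y_i(h)$. Apply Lemma~\ref{lem:tanaka}(a) to $g(u)=\psi(y+u)$ and discard the term $-g/4$:
\[
\sum_xH_h(x)\psi(Y_i(x))\le\psi(y)+\omega\big(2J-4rD(-y)\big),\qquad J=\int_{|y+u|<r}D(u)\,du.
\]
We claim that
\begin{equation}\label{eq:claim}
2J-4rD(-y)\le w-4re^{-2r}c.
\end{equation}
If $|y|\le3r$, the interval defining $J$ lies in $[-4r,4r]$, so $2J\le w$. Also $D(-y)\ge e^{-2r}c$ by Lemma~\ref{lem:tanaka}(c), and~\eqref{eq:claim} follows. Otherwise, by symmetry, let $y>3r$. The interval defining $J$ has length $2r$ and lies to the left of $-2r$. By Lemma~\ref{lem:tanaka}(b), $J\le\int_{-4r}^{-2r}D$. By parts (b) and (c), $D(u)\ge e^{-r}c$ for $-2r\le u\le0$. Hence $w\ge2J+4re^{-r}c$, which again gives~\eqref{eq:claim}.

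Since $1\le\psi\le1+\omega r^2$, we obtain
\[
\sum_xH_h(x)\psi(Y_i(x))\le\psi(y)(1+\omega w-\gamma c)\le\psi(y)\,e^{\omega w-\gamma c}.
\]
Only the speaker's share changes from $h$ to a child. So the sum of $He^{\gamma\Lambda-\omega W}\prod_j\psi(Y_j)$ over the children of $h$ is at most its value at $h$. At the root this value is $(1+\omega r^2)^n\le e^{\omega\theta^2}$, and at the leaves $\prod_j\psi(Y_j)\ge1$.
\end{proof}

\subsection{Comparison with a Gaussian shift}\label{sec:compare}

Let $G$ be a standard normal variable, and define for $a\in\RR$ and $v\ge0$
\[
B(a,v)=e^{-v/8}\,\EE\, e^{-|a+\sqrt v\,G|/2}.
\]
If $p_\pm$ are the densities of $N(\pm\sqrt v/2,1)$, then $B(a,v)=\int\min\{e^{a/2}p_+,\,e^{-a/2}p_-\}$. Splitting this integral at any point $z$ gives
\begin{equation}\label{eq:bayes}
B(a,v)\le e^{a/2}\,\Phi(z-\sqrt v/2)+e^{-a/2}\,\Phi(-z-\sqrt v/2).
\end{equation}

\begin{lemma}\label{lem:gauss}
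For every balanced labeling and every $v\ge0$,
\[
\sum_{x\in\cL:\ W(x)\ge v}H(x)\,e^{-|\ell(x)|/2}\le B(\ell_0,v)+20\sqrt r.
\]
\end{lemma}

\begin{proof}
Put $\delta=4r$, so that $w\le4\delta$. For $g_0(a)=e^{-|a|/2}$, the measure $g_0''-g_0/4$ is a point mass $-1$ at zero. Hence, for $\tau>0$,
\begin{equation}\label{eq:pde}
\partial_a^2B-\tfrac14B=-k,\qquad\partial_\tau B=-\tfrac12k,\qquad\text{where }k(a,\tau)=\frac{e^{-\tau/8-a^2/(2\tau)}}{\sqrt{2\pi\tau}}.
\end{equation}
Direct differentiation shows that $|\partial_ak|$ and $|\partial_\tau k|$ are both at most $\tau^{-3/2}$.

Let $V(h)=v+8\delta-W(h)$. Call $h$ \emph{active} if it is internal and $W(h)<v$. Fix an active node, and write $a=\ell(h)$, $V=V(h)$ and $V'=V-w(h)$. Then $V>8\delta$, so $V'\ge V/2>4\delta$. By Lemma~\ref{lem:tanaka}(a) and~\eqref{eq:pde},
\[
\sum_xH_h(x)B(\ell(x),V')-B(a,V)=\frac12\int_{V'}^Vk(a,\tau)\,d\tau-\int k(a+u,V')D_h(u)\,du.
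\]
Let $k_0=k(a,V')$ and $L=(V')^{-3/2}$. The first term on the right is at most $(k_0+4\delta L)\,w(h)/2$. Restricting the last integral to $|u|\le\delta$ shows that it is at least $(k_0-\delta L)\,w(h)/2$. So the right side is at most
\[
\tfrac52\,\delta Lw(h)\le E(h):=8\delta\int_{V'}^V\tau^{-3/2}\,d\tau.
\]
Along any path, the intervals $(V',V)$ of the active nodes are disjoint and lie above $4\delta$. Hence $E$ sums to at most $8\sqrt\delta$ along the path. Since $H\le(Q^++Q^-)/2$, it follows that $\sum_{h\text{ active}}H(h)E(h)\le8\sqrt\delta$.

Let $\mathcal F$ be the set of first non-active nodes on the paths from the root. Summing the one-step bound over the active nodes with weights $H(h)$ gives
\begin{equation}\label{eq:frontier}
\sum_{h\in\mathcal F}H(h)B(\ell(h),V(h))\le B(\ell_0,v+8\delta)+8\sqrt\delta\le B(\ell_0,v)+8\sqrt\delta.
\end{equation}
Every leaf with $W\ge v$ lies in the subtree of a node $h\in\mathcal F$ with $W(h)\ge v$. Such a node has $0<V(h)\le8\delta$. By Lemma~\ref{lem:tanaka}(a) applied to translates of $g_0$, the sum of $He^{-|\ell|/2}$ over the leaves of this subtree is at most $H(h)e^{-|\ell(h)|/2}$. By~\eqref{eq:pde},
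\[
e^{-|\ell(h)|/2}=B(\ell(h),0)\le B(\ell(h),V(h))+\sqrt{V(h)/(2\pi)}\le B(\ell(h),V(h))+2\sqrt\delta.
\]
Now sum over these nodes, and use~\eqref{eq:frontier}, $B\ge0$ and $\sum_{\mathcal F}H\le1$. The total error is $10\sqrt\delta=20\sqrt r$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:tradeoff} and~\ref{thm:main}}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
The statement about $\Thr_z$ follows from Lemma~\ref{lem:threshold} and the Berry--Esseen theorem. The error there is $O(n^{-1/2}+t/n)$.

For a general protocol, first suppose $t\le2\log n$. The passive adversary shows that $\eps_++\eps_-\le1=\Phi(z)+\Phi(-z)$. This suffices, because $t/\sqrt n\le\sqrt{2t\log n/n}$.

Otherwise, set
\[
s=t-\sqrt{2t\log n}>0,\qquad\eta=\sqrt{\frac{\log n}n},\qquad\omega=\frac\eta{r^2},\qquad v=\theta^2\,[1-4r-3\eta]_+.
\]
Let $\gamma$ be as in Lemma~\ref{lem:clock}, and apply Theorem~\ref{thm:reduction} with $M=2\gamma$. At every leaf, $e^{-|\ell|/2}=e^{-\gamma(s-\Lambda)}$. Since $rs=\theta^2/2$,
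\[
\gamma s=\frac{2\omega\theta^2e^{-2r}}{1+\eta}\ge2\omega\theta^2(1-2r-\eta).
\]
If $v>0$, Lemma~\ref{lem:clock} gives
\[
\sum_{x\in\cL:\ W(x)<v}H(x)e^{-|\ell(x)|/2}\le e^{\omega v+\omega\theta^2-\gamma s}\le e^{-\omega\theta^2\eta}=e^{-n\eta^2}=\frac1n.
\]
If $v=0$, this sum is empty. Together with Lemma~\ref{lem:gauss}, we get
\[
\Risk\le B(\ell_0,v)+20\sqrt r+1/n.
\]
Let $\xi_0=20\sqrt r+1/n+\theta(4r+3\eta)$. We have $0\le\theta-\sqrt v\le\theta(4r+3\eta)$ and $e^{\ell_0/2}+e^{-\ell_0/2}\ge1$. So~\eqref{eq:risk} and~\eqref{eq:bayes} give
\[
e^{\ell_0/2}\alpha_++e^{-\ell_0/2}\alpha_-\le e^{\ell_0/2}\big(\Phi(z-\theta/2)+\xi_0\big)+e^{-\ell_0/2}\big(\Phi(-z-\theta/2)+\xi_0\big).
\]
Therefore $\alpha_+\le\Phi(z-\theta/2)+\xi_0$ or $\alpha_-\le\Phi(-z-\theta/2)+\xi_0$. By~\eqref{eq:round}, $\eps_b\le\alpha_b+1/n$.

It remains to collect the errors. We have $t/\sqrt n-\theta/2=\sqrt{2t\log n/n}$. Since $s\le t\le\sqrt{n\log n}$,
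\[
\sqrt r\le\sqrt{\frac{2t}n},\qquad\theta r\le\frac{4t^2}{n^{3/2}}=O\Big(\sqrt{\frac tn}\Big),\qquad\theta\eta\le2\sqrt{\frac{t\log n}n}.
\]
Thus $\xi_0=O(\sqrt{t\log n/n})$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $t\le\sqrt{n\log n}$, take $z=0$ in Theorem~\ref{thm:tradeoff}. For larger $t$, let $t'=\lfloor\sqrt{n\log n}\rfloor$. Then $0\le\min_b\eps_b(\Thr_0,t)\le\eps(n,t)\le\eps(n,t')$. Both $\Phi(-t/\sqrt n)$ and $\Phi(-t'/\sqrt n)$ are $O(n^{-1/2})$, so the claim follows from the case of $t'$.
\end{proof}

\section{Strongly adaptive adversaries}\label{sec:strong}

A \emph{strongly adaptive} adversary~\cite{GKP15} sees the message that an uncorrupted speaker intends to send. It may then corrupt the speaker and replace the message. Define $\eps^{\rm str}(n,t)$ as before, with this adversary. Against majority it replaces only unfavorable signs, so each corruption moves the sum by two. A party can limit this loss by revealing its vote gradually.

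\begin{theorem}\label{thm:strong}
Let $t/\sqrt n\to\kappa>0$. Against majority, the optimal strongly adaptive attack fails with probability $\Phi(-2\kappa)+o(1)$. On the other hand,
\[
\Phi(-\sqrt2\,\kappa)-o(1)\le\eps^{\rm str}(n,t)\le\Phi(-\kappa)+o(1).
\]
\end{theorem}

\begin{proof}
Against majority, the adversary can move the sum by at most $2t$, and replacing the first $t$ unfavorable signs is optimal. The first claim follows from the central limit theorem. The upper bound on $\eps^{\rm str}$ follows from Corollary~\ref{cor:regimes}.

For the lower bound, fix integers $L,T\ge1$. Each party in turn announces the steps of a simple random walk started at zero. It stops when the maximum of the walk exceeds the minimum by $L$, or after $T$ steps. Its vote is its final position. The output is the sign of the sum of the votes, with ties broken by the first message.

An honest vote has mean zero, and its variance $\sigma^2$ equals the expected number of steps. Without the cap $T$, enlarging the range from $j$ to $j+1$ takes $j+1$ steps in expectation, by the gambler's ruin formula. Hence $\sigma^2\to L(L+1)/2$ as $T\to\infty$.

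Sample all the honest walks in advance, and let $X_1,\dots,X_n$ be their votes. Let $C$ be the corrupted set. For $i\in C$, let $U_i$ be the position to which the intended step would have led at the moment of corruption. The actual vote of $i$ is within $L$ of the position before that step, so it is at most $U_i+L+1$. The actual sum is therefore at most
\[
\sum_{i=1}^nX_i+t(L+1)+\sum_{i\in C}(U_i-X_i).
\]
The later steps of the honest walks of the corrupted parties are never revealed or used. So, conditioned on everything the adversary sees, the variables $U_i-X_i$ for $i\in C$ are independent, centered and bounded by $L$. By Chebyshev's inequality, their sum exceeds $n^{1/3}$ with probability at most $tL^2n^{-2/3}=o(1)$. The output is thus $-1$ with probability at least
\[
\Pr\Big(\sum_{i=1}^nX_i<-t(L+1)-n^{1/3}\Big)-o(1)=\Phi\Big(-\frac{\kappa(L+1)}\sigma\Big)-o(1).
\]
The same bound holds for the output $+1$. Letting $T\to\infty$ and then $L\to\infty$ gives $(L+1)/\sigma\to\sqrt2$.
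\end{proof}

For $L=1$ this protocol is majority. Taking $L=2$ and $T$ large already lowers the constant from $2$ to nearly $\sqrt3$.

\end{document}
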